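\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,array}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\mathrm{ev}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Steinberg modules of $\Z$ and multiple zeta values]
{Asymptotic computations for the Steinberg modules of $\Z$ and for
multiple zeta values of given depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract} -- For every $d$, we prove that the multiple zeta values
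of weight $N$ and depth at most $d$ span a space whose dimension is at most
$1+O(\log N/N)$ times the number predicted by Broadhurst and Kreimer. We also
prove that, in every rank, the bar complex of the Steinberg modules of $\Z$ has
$\ell^2$-homology in one degree only. This is the $\ell^2$ form of the Koszul
property behind Rognes' connectivity conjecture. We do not obtain the exact form
of either conjecture.

\medskip
\centerline{\bf Calculs asymptotiques pour les modules de Steinberg et les
multiz\^etas}
\smallskip

\noindent{\bf R\'esum\'e} -- En toute profondeur, la majoration pr\'edite par
Broadhurst et Kreimer est \'etablie \`a un facteur $1+O(\log N/N)$ pr\`es, o\`u
$N$ est le poids. La propri\'et\'e de Koszul des modules de Steinberg de $\Z$ est
\'etablie au sens $\ell^2$.

\section{Vorono\"i's complex and the period relations}

Fix $d\ge1$, put $\Gamma_d=GL_d(\Z)$, and let $\St_d$ be the Steinberg module of
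$\Q^d$ with complex coefficients. Let $X_d^*$ be the space of nonzero positive
semidefinite real forms in $d$ variables with rational kernel, taken up to
scaling, and let $\partial X_d^*$ be the subset of degenerate forms. The perfect
forms cut $X_d^*$ into cells \cite{V}. The cells which are not contained in
$\partial X_d^*$ have finite stabilizers and fall into finitely many orbits. After
a shift by $d-1$, the chain complex of $(X_d^*,\partial X_d^*)$ is a finite
resolution of $\St_d$ by finitely generated projective $\C\Gamma_d$-modules.
Elbaz-Vincent, Gangl and Soul\'e \cite{EGS} computed this complex for $d=5,6$ and
used it to control the rank filtration in $K$-theory. We apply it to the depth
filtration of multiple zeta values, as Goncharov did in small depth \cite{G1,G2}.
To reach all depths we shall need the list of cells only for $d=2$.

In that case there is one class of perfect forms, that of the hexagonal form
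$a^2-ab+b^2$, with minimal vectors $\pm e_1,\pm e_2,\pm(e_1+e_2)$. Define
$s,U\in\Gamma_2$ by
\[ se_1=e_2,\quad se_2=e_1,\qquad Ue_1=e_2,\quad Ue_2=-e_1-e_2 . \]
The cell of the hexagonal form is a triangle. Its stabilizer
$D'=\langle s,U,-1\rangle$ has order $12$. The stabilizer $D$ of the edge
$\{e_1,e_2\}$ consists of the $8$ signed permutation matrices, and it acts on the
orientation by the sign $\epsilon$ of the permutation. So, for any
$\C\Gamma_2$-module $W$,
\begin{equation}\label{vor}
\Hom_{\Gamma_2}(\St_2,W)=
\ker\big(1+U+U^2:\ W^{D,\epsilon}\longrightarrow W^{D',\det}\big),
\end{equation}
where the superscripts denote isotypic parts.

Now let $W$ be a $\C\Gamma_d$-module. For $1\le i<d$, let $s_i$ and $U_i$ be the
matrices $s$ and $U$ placed in the coordinates $i,i+1$. Let $W^+$ be the subspace
fixed by all diagonal matrices, and put
\[ W_i=\{f\in W^+:\ s_if=-f,\ (1+U_i+U_i^2)f=0\}. \]
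We study the number $a(W)=\dim W^+/\sum_iW_i$. It can also be written
\begin{equation}\label{aW}
a(W)=\dim W^+-\sum_i\dim W_i+\dim\ker\Big(\bigoplus_iW_i\to W^+\Big).
\end{equation}
Each space on the right is the kernel, on a power of $W$, of a matrix over
$\Z\Gamma_d$ which does not depend on $W$.

Let $P_{d,k}$ be the space of homogeneous polynomials of degree $k$ in
$x=(x_1,\dots,x_d)$. Let $\cN$ be a von Neumann algebra with a faithful normal
trace $\tau$ such that $\tau(1)=1$. Put $H=L^2(\cN)$, and let $\rho$ be a
homomorphism from $\Gamma_d$ to the unitary group of $\cN$. The group $\Gamma_d$
acts on $P_{d,k}\otimes H$ by
\[ (\gamma f)(x)=\rho(\gamma)f(x\gamma). \]
For such a module, dimensions are von Neumann dimensions \cite{Lu}, and
$\sum W_i$ is replaced by its closure. We write $\Tr$ for the trace
$\mathrm{tr}\otimes\tau$ on $\mathrm{End}(P_{d,k})\otimes\cN$, and
$\|T\|_2^2=\Tr(T^*T)$. Only the case $H=\C$ is needed for Theorem~\ref{BKthm}.

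Let $\T$ be the unit circle, with measure $1$. We regard $P_{d,k}\otimes H$ as a
subspace of $L^2(\T^d;H)$, and call $S$ the orthogonal projection onto it. The
signed permutation matrices act unitarily on $L^2(\T^d;H)$. Let $\Pi$ be the
projection onto the vectors fixed by the diagonal ones. Put
\[ \Omega=\{(x,y)\in\T^2:\ |x+y|>1,\ |x-y|>1\}. \]
This is the set where the binary form $|ax+by|^2$ has exactly the minimal vectors
$\pm e_1,\pm e_2$. On its boundary the form is hexagonal. Equivalently,
$(x,y)\in\Omega$ when the smaller angle between the lines $\mathbb Rx$ and
$\mathbb Ry$ exceeds $\pi/3$. So $\Omega$ has measure $1/3$.

For $x\in\T^d$, let $G(x)$ be the graph on $\{1,\dots,d\}$ whose edges are the
pairs $\{i,j\}$ with $(x_i,x_j)\in\Omega$. Three lines through the origin divide a
half-turn into three angles, one of which is at most $\pi/3$. Therefore
\begin{equation}\label{tri}
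G(x)\ \text{contains no triangle}.
\end{equation}
Finally, let $\chi_i$ be the indicator function of the condition
$(x_i,x_{i+1})\in\Omega$. The operator $Q_i=\chi_i\,(1-s_i)/2$ is an orthogonal
projection of $L^2(\T^d;H)$ which commutes with $\Pi$.

\section{Asymptotic computations}

\subsection{}
Define rational numbers $c_d$ by
\begin{equation}\label{cd}
\sum_{d\ge0}c_dt^d=\frac1{1-t/2+t^2/24}\,.
\end{equation}
Thus $c_d=2\sqrt3\,(\alpha_+^{d+1}-\alpha_-^{d+1})$ with
$\alpha_\pm=(3\pm\sqrt3)/12$, and $\alpha_+=0.394\ldots$ The first values are
\[
\setlength{\extrarowheight}{3pt}
\begin{array}{|c|c|c|c|c|c|c|c|}
\hline
d&0&1&2&3&4&5&6\\ \hline
c_d&1&1/2&5/24&1/12&19/576&5/384&71/13824\\ \hline
\end{array}
\]
In this section the implied constants depend only on $d$, and we put
$\nu=1+(-1)^k\tau(\rho(-1))$.

\begin{prop}\label{main}
For $d\ge2$ and $k\ge2$,
\[ a(P_{d,k}\otimes H)\le\nu\,c_d\dim P_{d,k}+O(k^{d-2}\log k). \]
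\end{prop}

\subsection{}
The reason is that, for large $k$, the relations $W_i$ are close to commutation
relations between the pairs of points of $\T$ which lie in $\Omega$. The precise
statement is the following.

\begin{prop}\label{two}
Let $d=2$, $k\ge0$ and $W=P_{2,k}\otimes H$. Let $E$ be the orthogonal projection
onto $W_1$. Then
\[ \|(E-Q_1\Pi)S\|_2^2=O(\log(k+2)). \]
\end{prop}

\subsection{}
Both proofs use a trace estimate. Let $d\ge2$. Let $m:\T^d\to[0,1]$ be a function
which depends only on the labelled graph $G(x)$, and let $g$ be a signed
permutation matrix. Then
\begin{equation}\label{trace}
\Tr(S\,m\,g\,S)=
\begin{cases}
(\pm1)^k\,\tau(\rho(g))\dim P_{d,k}\int m&\text{if } g=\pm1,\\
O\big((k+1)^{d-2}\log(k+2)\big)&\text{otherwise}.
\end{cases}
\end{equation}

To see this we may assume $k\ge2$. The monomials $x^b$ are orthonormal, so the
trace is $\tau(\rho(g))\sum_{|b|=k}\langle m\,gx^b,x^b\rangle$. If $g$ is
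diagonal, the sum is $\int m$ times the trace of $g$ on $P_{d,k}$. That trace is
the coefficient of $t^k$ in $(1-t)^{-n}(1+t)^{n-d}$, where $n$ is the multiplicity
of the eigenvalue $1$. It is $O(k^{d-2})$ when $0<n<d$.

Suppose that the permutation $w$ underlying $g$ has $d-r$ cycles, with $r\ge1$.
The sum is bounded by $\sum_b|\widehat m(b-wb)|$. The map $b\mapsto b-wb$ takes
$O(k^r)$ values, each of them $O(k^{d-1-r})$ times. By the inequalities of
Cauchy--Schwarz and Bessel the sum is $O(k^{d-1-r/2})$, which suffices for
$r\ge2$. If $r=1$, then $w$ is a transposition $(ij)$ and $b-wb=n(e_i-e_j)$ with
$|n|\le k$. As a function of $x_i$ alone, $m$ is a step function with at most
$4(d-1)$ jumps. Hence $\widehat m(n(e_i-e_j))=O(1/(1+|n|))$, and the sum is
$O(k^{d-2}\log k)$.

\subsection{}
We prove Proposition~\ref{two}. Write $Q=Q_1\Pi$. Since $SE=E$ and $QE=\chi_1E$,
\begin{equation}\label{split}
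\|(E-Q)S\|_2^2=\big(\Tr(SQS)-\Tr E\big)+2\Tr\big(E(1-\chi_1)E\big).
\end{equation}
We have $Q=\frac18\sum_{g\in D}\epsilon(g)\chi_1g$ and $\int\chi_1=1/3$. So
\eqref{trace} gives
\[ \Tr(SQS)=\nu(k+1)/24+O(\log(k+2)). \]
An element $g\ne\pm1$ of $D$ or $D'$ has two distinct roots of unity as
eigenvalues, so its trace on $P_{2,k}$ is bounded. Taking the traces of the
isotypic idempotents in \eqref{vor}, we obtain
\[ \Tr E\ge\dim W^{D,\epsilon}-\dim W^{D',\det}
=\nu(k+1)\Big(\frac18-\frac1{12}\Big)+O(1). \]
The two main terms are equal. Hence the first term on the right of \eqref{split}
is bounded above by $O(\log(k+2))$.

For $(x,y)\in\C^2$, let $\ev_{x,y}:W\to H$ be the evaluation map. Then
\[ \|\ev_{x,y}\|_2^2=\sum_{j=0}^k|x|^{2j}|y|^{2k-2j},\qquad
\Tr\big(E(1-\chi_1)E\big)=\int_{\T^2-\Omega}\|\ev_{x,y}E\|_2^2 . \]
The integrand is unchanged when $y$ is replaced by $-y$. It is therefore enough
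to integrate over the part where $z=-x-y$ satisfies $|z|\le1$. There
$y=-xe^{i\theta}$ with $|\theta|\le\pi/3$, and
\[ 1-|z|^2=2\cos\theta-1\ge1-3|\theta|/\pi . \]
The boundary of Vorono\"i's triangle gives the identity
\[ \ev_{x,y}E=-\rho(U)\,\ev_{y,z}E-\rho(U^2)\,\ev_{z,x}E . \]
It follows that
\[ \|\ev_{x,y}E\|_2^2\le4\sum_{j=0}^k|z|^{2j}
\le4\min\Big(k+1,\ \frac1{1-3|\theta|/\pi}\Big). \]
The integral of the right side is $O(\log(k+2))$. This proves
Proposition~\ref{two}.

\subsection{}
We turn to Proposition~\ref{main}. Let $W=P_{d,k}\otimes H$. Let $X$ be the
projection onto the orthogonal complement of $\sum W_i$ in $W^+$, so that
$a(W)=\Tr X$.

Fix $i$. Under the copy of $\Gamma_2$ in the coordinates $i,i+1$ there is an
orthogonal decomposition
\[ W=\bigoplus_{j=0}^k(P_{2,j}\otimes H)\otimes P_{d-2,k-j}, \]
with trivial action on the last factor. Let $E_i$ and $\Pi_i$ act on each
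$P_{2,j}\otimes H$ as the operators $E$ and $\Pi$ of Proposition~\ref{two}. The
projection $E_i$ commutes with the diagonal matrices, and it maps $W^+$ onto
$W_i$. Hence $E_iX=0$. We also have $\Pi_iX=X$. Proposition~\ref{two} now gives
\begin{equation}\label{small}
\|Q_iX\|_2^2\le\|(Q_i\Pi_i-E_i)S\|_2^2
=\sum_{j=0}^k\dim P_{d-2,k-j}\;O(\log(j+2))=O(k^{d-2}\log k).
\end{equation}

Next we describe the common kernel of the $Q_i$. For $x\in\T^d$, make the
symmetric group $\mathfrak S_d$ into a graph $\mathcal G(x)$ by joining $w$ to
$ws_i$ whenever $\chi_i(xw)=1$. This graph depends only on $G(x)$. Let $C(x)$ be
the connected component of the identity, and put
\[ (Zf)(x)=\frac1{|C(x)|}\sum_{w\in C(x)}(wf)(x),\qquad f\in L^2(\T^d;H). \]
Attach to $f$ the functions $F_x(w)=(wf)(x)$ on $\mathfrak S_d$. Then
$d!\,\|f\|^2=\int\|F_x\|^2dx$. In these terms $Z$ replaces $F_x$ by its mean on
each component of $\mathcal G(x)$, and $\sum_iQ_i$ acts as half the Laplacian of
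$\mathcal G(x)$. So $Z$ is an orthogonal projection. Only finitely many graphs
occur, so there is a constant $\kappa$, depending only on $d$, with
\[ 1-Z\le\kappa\sum_iQ_i . \]
Moreover $Z$ commutes with $\Pi$, because $G(x)$ is insensitive to the signs of
the $x_i$. As $X\le\Pi$ and $X\le S$, we find
\[ \Tr X=\Tr(XZ\Pi X)+\Tr\big(X(1-Z)X\big)
\le\Tr(SZ\Pi S)+\kappa\sum_i\|Q_iX\|_2^2 . \]
The operator $Z\Pi$ is a sum $\sum_gm_g\,g$ over the signed permutation matrices.
Each $m_g$ depends only on $G(x)$, and $m_{\pm1}(x)=2^{-d}/|C(x)|$. By
\eqref{trace} and \eqref{small},
\begin{equation}\label{int}
a(W)\le\nu\dim P_{d,k}\cdot2^{-d}\int_{\T^d}\frac{dx}{|C(x)|}+O(k^{d-2}\log k).
\end{equation}

\subsection{}
It remains to evaluate the integral. Let $G$ be a finite graph. Call two
orderings of its vertices equivalent if one passes from the first to the second
by repeatedly exchanging two consecutive vertices which are joined by an edge.
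Let $n(G)$ be the number of classes. The components of $\mathcal G(x)$ are the
classes for $G(x)$, so $\sum_w1/|C(xw)|=n(G(x))$. The integral in \eqref{int} is
therefore $n_d/d!$, where $n_d=\int n(G(x))\,dx$.

Suppose that $G$ is not empty. In a given class, the vertices which can be moved
to the first place form a nonempty clique. The classes for which this clique
contains a given clique $K$ correspond bijectively to the classes for $G-K$.
Inclusion and exclusion gives the identity of Cartier and Foata \cite{CF},
\[ \sum_K(-1)^{|K|}\,n(G-K)=0, \]
where $K$ runs over all cliques, including the empty one.

By \eqref{tri}, the cliques of $G(x)$ have at most two vertices. The event that
$\{i,j\}$ is an edge has probability $1/3$, and it is independent of
$G(x)-\{i,j\}$. Integrating the identity, we get
\[ n_d=d\,n_{d-1}-\frac13\binom d2n_{d-2},\qquad n_0=n_1=1 . \]
So $2^{-d}n_d/d!$ satisfies the recursion $c_d=c_{d-1}/2-c_{d-2}/24$, with the
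same initial values as $c_d$. This completes the proof of Proposition~\ref{main}.

\subsection{}
Let $V=x^2\Q[x^2]$, and identify $V^{\otimes d}$ with a space of polynomials in
$x_1,\dots,x_d$. Let $R\subset V\otimes V$ be the space of antisymmetric
polynomials $\varphi$ such that
\[ \varphi(x,y)+\varphi(y,-x-y)+\varphi(-x-y,x)=0 . \]
These are the restricted even period polynomials. By the theorem of Eichler and
Shimura, the part of $R$ of even degree $k$ has the dimension of the space of cusp
forms of weight $k+2$, which is $k/12+O(1)$. Let $A=T(V)/(R)$. We write $A_d$ for
its part of tensor length $d$, and $A_{d,k}$ for the part of $A_d$ of polynomial
degree $k$. There is an exact sequence
\begin{equation}\label{kos}
R\otimes A_{d-2}\longrightarrow V\otimes A_{d-1}\longrightarrow A_d
\longrightarrow0 .
\end{equation}
The first map is expected to be injective, so that $A$ would be a Koszul algebra
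of global dimension two. Enriquez and Lochak \cite{EL} isolated this statement as
one part of Brown's homological conjecture \cite{Br2}.

\begin{cor}\label{alg}
For $d\ge2$ and even $k\ge2$,
\[ \dim A_{d,k}=2c_d\,\frac{k^{d-1}}{(d-1)!}+O(k^{d-2}\log k). \]
In degree $k$, the kernel of the first map of \eqref{kos} has dimension
$O(k^{d-2}\log k)$.
\end{cor}

Take $H=\C$ and $W=P_{d,k}$, so that $\nu=2$. The degree $k$ part of
$V^{\otimes d}\otimes\C$ has codimension $O(k^{d-2})$ in $W^+$. Its intersections
with the $W_i$ span the relations of $A_{d,k}\otimes\C$. Hence
$\dim A_{d,k}=a(W)+O(k^{d-2})$, and Proposition~\ref{main} gives the upper bound.
By induction on $d$, the first two terms of \eqref{kos} have dimensions
\[ \frac{c_{d-2}}{12}\,\frac{k^{d-1}}{(d-1)!}\qquad\text{and}\qquad
c_{d-1}\,\frac{k^{d-1}}{(d-1)!} \]
in degree $k$, up to $O(k^{d-2}\log k)$. Since $c_{d-1}-c_{d-2}/12=2c_d$, the lower
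bound and the assertion on the kernel follow.

\section{$\ell^2$-homology of Steinberg modules}

For a lattice $L$, write $\St(L)$ for the Steinberg module of $L\otimes\Q$.
Concatenation of apartments defines products
$\St(L)\otimes\St(L')\to\St(L\oplus L')$. The bar complex $B(d)$ has terms
\[ B_r(d)=\bigoplus_{\substack{\Z^d=L_1\oplus\dots\oplus L_r\\ L_i\ne0}}
\St(L_1)\otimes\dots\otimes\St(L_r), \]
and its differential is the alternating sum of the products of adjacent factors.
Over a field, the analogous complex has homology only in degree $d$
\cite{MNP,MPW}. This Koszul property leads to the connectivity conjecture of
Rognes \cite{Ro} for fields \cite{MPW}. The conjecture fails in general \cite{Cx}.
To our knowledge both statements are open for $\Z$; see \cite[\S1.3]{CRR}.

Let $\cN$ now be the group von Neumann algebra of $\Gamma_d$. For a bounded
complex $C$ of $\C\Gamma_d$-modules, put
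\[ b_q^{(2)}(C)=\dim_{\cN}\operatorname{Tor}^{\C\Gamma_d}_q(\cN,C). \]
The complexes below have finite resolutions by finitely generated projective
modules, built from Vorono\"i's complexes. For these, the numbers $b_q^{(2)}$ are
unchanged by induction from a subgroup and satisfy the K\"unneth formula
\cite[Ch.~1 and~6]{Lu}.

Borel--Serre duality \cite{BS} gives
$b_q^{(2)}(\St_n)=b^{(2)}_{n(n-1)/2-q}(\Gamma_n)$. For $n\ge3$ the group
$SL_n(\mathbb R)$ has no discrete series, so all $\ell^2$-Betti numbers of its
lattices vanish \cite{Bo,Ga}. The group $\Gamma_2$ is virtually free, with Euler
characteristic $-1/24$. Hence $b_q^{(2)}(\St_n)=0$ with two exceptions:
\begin{equation}\label{st}
b_0^{(2)}(\St_1)=\frac12,\qquad b_0^{(2)}(\St_2)=\frac1{24}.
\end{equation}

\begin{thm}\label{l2}
For every $d\ge1$ we have $a(\ell^2\Gamma_d)=c_d$ and
\[ b_q^{(2)}(B(d))=\begin{cases}c_d&\text{if } q=d,\\ 0&\text{otherwise}.
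\end{cases} \]
\end{thm}

The case $d=1$ is clear, so let $d\ge2$. We use the following theorem of
Boschheidgen and Jaikin-Zapirain \cite{BJ}. Let $\Gamma$ be a sofic group, for
instance a residually finite one. Let $P$ be a finite dimensional complex
representation of $\Gamma$, not necessarily unitary, and let $M$ be a matrix over
$\C\Gamma$. Then the kernel of $M$ on $(P\otimes\ell^2\Gamma)^n$, for the diagonal
action, has $\dim P$ times the von Neumann dimension of its kernel on
$(\ell^2\Gamma)^n$. By \eqref{aW} this gives
\[ a(P_{d,k}\otimes\ell^2\Gamma_d)=\dim P_{d,k}\cdot a(\ell^2\Gamma_d). \]
Apply Proposition~\ref{main} to the regular representation, for which $\nu=1$, and
let $k$ tend to infinity. We obtain
\begin{equation}\label{up}
a(\ell^2\Gamma_d)\le c_d .
\end{equation}

The summands of $B(d)$ in which some $L_i$ has rank at least $3$ form a
subcomplex, all of whose $\ell^2$-Betti numbers vanish. So we may replace $B(d)$
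by the quotient $B'(d)$. Sorting its summands by the rank of $L_1$ gives an exact
sequence of complexes
\[ 0\to\operatorname{Ind}\big(\St_2\otimes B'(d-2)\big)[1]\to B'(d)\to
\operatorname{Ind}\big(\St_1\otimes B'(d-1)\big)[1]\to0 . \]
Here $[1]$ raises degrees by one, and $B'(0)=\C$. By induction and \eqref{st}, the
only nonzero $\ell^2$-Betti number of the left term is $c_{d-2}/24$, in degree
$d-1$. That of the right term is $c_{d-1}/2$, in degree $d$. Therefore
$b_q^{(2)}(B(d))=0$ for $q\ne d-1,d$, and
\begin{equation}\label{euler}
b_d^{(2)}(B(d))-b_{d-1}^{(2)}(B(d))=c_d .
\end{equation}

The higher Tor groups of the terms of $B'(d)$ have dimension zero. So
$b_d^{(2)}(B(d))$ is the dimension of the kernel of
$\cN\otimes B_d(d)\to\cN\otimes B_{d-1}(d)$, the tensor products being over
$\C\Gamma_d$. Put $W=\ell^2\Gamma_d$. For a finitely presented module $M$ we have
$\dim\cN\otimes M=\dim\Hom_{\Gamma_d}(M,W)$. By \eqref{vor}, the functor
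$\Hom_{\Gamma_d}(-,W)$ turns $B_d(d)\to B_{d-1}(d)$ into the alternating sum of
inclusions $\bigoplus W_i\to W^+$. Apply the equality of dimensions to $B_d(d)$,
to $B_{d-1}(d)$ and to the cokernel of the map between them. By \eqref{aW} we get
$b_d^{(2)}(B(d))=a(W)$. Now \eqref{up} and \eqref{euler} prove Theorem~\ref{l2}.

\section{Multiple zeta values}

\subsection{}
The number $\zeta(n_1,\dots,n_d)=\sum_{0<m_1<\dots<m_d}m_1^{-n_1}\cdots m_d^{-n_d}$
has weight $\sum n_i$ and depth $d$. Let $\mathcal Z_{N,d}$ be the $\Q$-span of
those of weight $N$ and depth at most $d$. Broadhurst and Kreimer \cite{BK}
conjectured that $\dim\mathcal Z_{N,d}/\mathcal Z_{N,d-1}$ is the number
$\beta(N,d)$ given by
\[ \sum\beta(N,d)\,u^Nt^d=
\frac{1+\mathbb E\,t}{1-\mathbb O\,t+\mathbb S\,t^2-\mathbb S\,t^4}\,, \]
where
\[ \mathbb E=\frac{u^2}{1-u^2},\qquad\mathbb O=\frac{u^3}{1-u^2},\qquad
\mathbb S=\frac{u^{12}}{(1-u^4)(1-u^6)}\,. \]
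The lower bound is a problem of transcendence. The upper bound is due to Zagier
for $d=2$ and to Goncharov for $d=3$ (see \cite{G1,G2}). Goncharov extended his
use of Vorono\"i's complex to $GL_4$ in \cite{G3}, and Tasaka \cite{Ta} obtained
the expected bound for totally odd values of depth $4$. For general $d$, the
theory of mixed Tate motives \cite{DG} gives the first inequality below with
$2^{-d}$ in place of $c_d$. We know of no earlier proof of the predicted constant
in all depths.

\begin{thm}\label{BKthm}
Fix $d\ge2$. Put $\gamma=2c_d$ if $N\equiv d\pmod2$, and $\gamma=c_{d-1}$
otherwise. As $N\to\infty$,
\[ \dim_\Q\mathcal Z_{N,d}\le\gamma\,\frac{N^{d-1}}{(d-1)!}+O(N^{d-2}\log N). \]
Consequently
\[ \dim_\Q\mathcal Z_{N,d}\le
\Big(1+O\Big(\frac{\log N}N\Big)\Big)\sum_{e\le d}\beta(N,e). \]
The same bounds hold for motivic multiple zeta values.
\end{thm}

There is a parallel statement in which the level grows. For an odd prime $p$, let
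$\mathcal Z_w(p)$ be the $\Q$-span of the convergent values
$(2\pi i)^j\mathrm{Li}_{n_1,\dots,n_r}(z_1,\dots,z_r)$ with $z_i^p=1$ and
$j+\sum n_i=w$. Deligne and Goncharov \cite{DG} bounded its dimension by
$((p+1)/2)^w$. Goncharov showed that this bound is not attained for $p\ge5$,
already in weight $2$; see \cite{G2,Zh,H} for results in small weight.

\begin{thm}\label{cyc}
For every $w\ge2$ we have $\dim_\Q\mathcal Z_w(p)\le(c_w+o(1))\,p^w$ as
$p\to\infty$.
\end{thm}

\subsection{}\label{mot}
Let $\cH=\bigoplus\cH_N$ be the algebra of motivic multiple zeta values, with its
depth filtration $\mathcal D_d$. We have $\mathcal D_0=\Q$, in weight $0$, and
$\mathcal D_d=0$ for $d<0$. The period map sends $\mathcal D_d\cap\cH_N$ onto
$\mathcal Z_{N,d}$. We use three known facts \cite{DG,Br1,Br2}.
\begin{itemize}
\item[i)] The free Lie algebra on $\sigma_3,\sigma_5,\dots$ acts on $\cH$, and
$\sigma_n$ lowers the weight by $n$. The elements killed by all $\sigma_n$ are the
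polynomials in $\zeta^{\mathfrak m}(2)$.
\item[ii)] Each $\sigma_n$ maps $\mathcal D_d$ into $\mathcal D_{d-1}$.
\item[iii)] Normalize $\sigma_{2n+1}$ so that its term of depth one is
$\mathrm{ad}(e_0)^{2n}e_1$, and let $T(V)$ act on $\cH$ by
$x^{2n}\mapsto\sigma_{2n+1}$. Then $R$ maps $\mathcal D_d$ into
$\mathcal D_{d-3}$.
\end{itemize}
Statement iii) expresses the relations of Ihara and Takao \cite{Ih,Sc}. The first
of them concerns $[\sigma_3,\sigma_9]-3[\sigma_5,\sigma_7]$, which corresponds to
$x^2y^2(y^2-x^2)^3$.

Let $C_n$ be the subspace of $\mathcal D_d\cap\cH_N$ killed by
$V^{\otimes(n+1)}$. Then $C_{-1}=0$, and $C_d$ is the whole space by ii). By i),
an element $\xi\in C_n$ defines a map $v\mapsto v\xi$ from $V^{\otimes n}$ to
$\Q[\zeta^{\mathfrak m}(2)]$. This map vanishes exactly when $\xi\in C_{n-1}$. A
word of length $n$ and polynomial degree $k$ lowers the weight by $k+n$. So we
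have injections
\[ C_n/C_{n-1}\hookrightarrow
\bigoplus_{j\ge0}\big(V^{\otimes n}\big)_{N-n-2j}^{\,*}
\otimes\zeta^{\mathfrak m}(2)^j . \]

For $n\le d-2$ the right side has dimension $O(N^{d-2})$. By ii) and iii), the
part of the ideal $(R)$ of length $n$ lowers the depth by $n+1$. For $n=d-1$ it
sends $\xi$ into $\mathcal D_0=\Q$. Hence the components with $j\ge1$ factor
through $A_{d-1}$, while the component $j=0$ has dimension $O(N^{d-2})$. For $n=d$
we have $v\xi\in\mathcal D_0$ for every $v$. So only the component $j=0$ occurs,
and it factors through $A_d$. Altogether
\[ \dim(\mathcal D_d\cap\cH_N)\le\dim A_{d,N-d}
+\sum_{j\ge1}\dim A_{d-1,N-d+1-2j}+O(N^{d-2}). \]
The algebra $A$ is zero in odd polynomial degree. If $N\equiv d\pmod2$ the sum
vanishes, and otherwise the first term vanishes. Corollary~\ref{alg}, together
with $A_1=V$, gives the first inequality of Theorem~\ref{BKthm}.

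For the second, let $f_d(u)$ be the coefficient of $t^d$ in
$(1-\mathbb Ot+\mathbb St^2-\mathbb St^4)^{-1}$. It satisfies
$f_d(-u)=(-1)^df_d(u)$. Near $u=1$ we have
$\mathbb E\sim\mathbb O\sim\frac12(1-u)^{-1}$ and
$\mathbb S\sim\frac1{24}(1-u)^{-2}$. By \eqref{cd},
\[ f_d\sim c_d(1-u)^{-d},\qquad
\mathbb Ef_{d-1}\sim\tfrac12c_{d-1}(1-u)^{-d}. \]
The poles other than $\pm1$ are at roots of unity and have order at most $d/2$.
Therefore $\beta(N,d)$ and $\sum_{e\le d}\beta(N,e)$ are both equal to
$\gamma N^{d-1}/(d-1)!+O(N^{d-2})$. This proves Theorem~\ref{BKthm}.

\subsection{}
We prove Theorem~\ref{cyc}. Let $\cH(p)$ be the algebra generated by the motivic
$2\pi i$ and the motivic iterated integrals $I(a_0;a_1,\dots,a_n;a_{n+1})$ with
$a_i\in\mu_p\cup\{0\}$. The periods of its part of weight $w$ contain
$\mathcal Z_w(p)$. The motivic Lie algebra of $\Z[\mu_p,1/p]$ acts on $\cH(p)$,
and its invariants are the polynomials in $2\pi i$. This Lie algebra is free, with
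$(p-1)/2$ generators in each positive weight \cite{DG}.

Write $\lambda(y)$ for the class of $y$ in $\Q(\mu_p)^\times\otimes\Q$, and put
$\lambda(0)=0$. For $b\in\F_p$ let $u_b=\lambda(1-e^{2\pi ib/p})$. The space $V(p)$
of generators of weight one is dual to the space with basis $u_b$,
$b\in\F_p^\times/\pm1$. So $V(p)$ is the space of even functions on $\F_p$ which
vanish at $0$. Define $R(p)\subset V(p)\otimes V(p)$ by the same equations as $R$.

The space $R(p)$ acts by zero on $\cH(p)$. This is due to Goncharov \cite{G2}, and
we recall why. An element $\varphi\in R(p)$ is a Lie element of weight two. By the
coproduct formula \cite{G4}, it acts through its values on the elements
$I(a_0;a_1,a_2;a_3)$. The same formula shows that the image in $\Lambda^2$ of the
reduced coproduct of such an element is $\Theta(a_1,a_2,a_3)-\Theta(a_0,a_1,a_2)$,
where
\[ \Theta(a,b,c)=\lambda(a-b)\wedge\lambda(b-c)+\lambda(b-c)\wedge\lambda(c-a)
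+\lambda(c-a)\wedge\lambda(a-b). \]
If $abc=0$, then $\Theta(a,b,c)=0$. Otherwise it equals
$u_x\wedge u_y+u_y\wedge u_z+u_z\wedge u_x$ with $x+y+z=0$ in $\F_p$, and
$\varphi$ vanishes on it.

Filter $\cH(p)_w$ by the length of words in the generators, as in \ref{mot}. The
words of length less than $w$ and weight at most $w$ contribute $O(p^{w-1})$.
Those of length $w$ contribute at most the dimension of $V(p)^{\otimes w}$ modulo
the ideal of $R(p)$. Let $W_p$ be the $\Gamma_w$-module of complex functions on
$\F_p^w$. The space $V(p)^{\otimes w}\otimes\C$ has codimension $O(p^{w-1})$ in
$W_p^+$. As in the proof of Corollary~\ref{alg}, we get
\[ \dim\cH(p)_w\le a(W_p)+O(p^{w-1}). \]

A given element $g\ne1$ of $\Gamma_w$ fixes at most $p^{w-1}$ points of $\F_p^w$
once $p$ is large. So these actions form a sofic approximation of $\Gamma_w$.
L\"uck's approximation theorem, in its sofic form \cite{ES}, states that the kernel
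of a matrix over $\Z\Gamma_w$ on a power of $W_p$ has dimension
$(\delta+o(1))p^w$, where $\delta$ is the von Neumann dimension of its kernel on
the same power of $\ell^2\Gamma_w$. By \eqref{aW} and Theorem~\ref{l2}, the
quotient $a(W_p)/p^w$ tends to $c_w$. Theorem~\ref{cyc} follows.

\subsection{}
These results stop short of the exact conjectures. To remove the error term in
Theorem~\ref{BKthm} by this route, one would have to show that the kernel in
Corollary~\ref{alg} is zero. We prove no lower bound for motivic multiple zeta
values. Theorem~\ref{l2} does not show that $B(d)$ itself is exact below degree
$d$.

The link between multiple zeta values and Vorono\"i's complex is Goncharov's
\cite{G1,G2,G3}. The link between polylogarithms and $B(d)$ is due to Charlton,
Radchenko and Rudenko \cite{CRR}. The estimate \eqref{trace} is of Szeg\H o type,
and the comparison of a dimension with a concentration estimate in \eqref{split}
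is in the spirit of Landau's density theorem \cite{La}. The lower bounds drawn
from \eqref{kos} and \eqref{euler} are the argument of Golod and Shafarevich. As
far as we know, the approximation of the period relations by the commutation
relations of a graph without triangles is new. No machine computation is used.

\end{document}
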